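\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\def\R{\mathbb{R}}\def\E{{\sf E}}\def\Pr{{\sf P}}\def\eps{\varepsilon}
\def\Ent{\mathrm{Ent}}\def\tr{\mathrm{tr}}\def\one{\mathbf 1}
\def\Rb{\mathbf{R}}\def\Kb{\mathbf{K}}\def\Pb{\mathbf{P}}\def\Lb{\mathbf{L}}
\title{Tur\'an's theorem for the orthogonality graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
For every $k\ge3$ and every sufficiently large $d$, we determine the largest
measurable subsets of the unit sphere in $\R^d$ containing no $k$ pairwise
orthogonal vectors. Up to null sets, they are the double caps
$\{x:(x\cdot e)^2>1/k\}$. This extends the recently proved double cap
conjecture from edges to all cliques. We also show that the density of a
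bipartite graph in the orthogonality graph is monotone in its edge set. This
proves Sidorenko's inequality there, and answers a question of
Kunszenti-Kov\'acs, Lov\'asz and Szegedy.
\end{abstract}

\section{Introduction}

Let $H_d$ be the graph on $S^{d-1}$ whose edges are the orthogonal pairs, and
let $\pi$ be the uniform probability measure on its nodes. Kunszenti-Kov\'acs,
Lov\'asz and Szegedy \cite{KLS} proposed $H_d$ as a test case for limits of
graphs of intermediate density. They constructed a measure on the homomorphisms
of a finite graph $G$ into $H_d$, whose total mass $t(G,d)$ serves as the density
of $G$. The construction applies if $G$ is {\it $d$-sparse}, that is, contains no
$K_{a,b}$ with $a+b>d$.

In the dense case, one of the main uses of subgraph densities is extremal graph
theory. We take up two of its basic questions in $H_d$: Tur\'an's, on when a
clique must appear, and Sidorenko's, on how rare a bipartite graph can be.

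Call a set {\it $K_k$-free} if it contains no $k$ pairwise orthogonal vectors.
By Bessel's inequality, the {\it double cap}
\[
D_e=\{x\in S^{d-1}:\ (x\cdot e)^2>1/k\}\qquad(e\in S^{d-1})
\]
is $K_k$-free. Its measure $\kappa_{d,k}$ is of order $d^{-1/2}(1-1/k)^{d/2}$ for
fixed $k$. For $k=2$, Witsenhausen \cite{Wit} asked for the largest such set,
and Kalai \cite{Kal} conjectured that it is $D_e$. Frankl and Wilson \cite{FW}
gave an exponentially small bound, and Ibiapina, Gomes, Pio, Belo and Ferreira
\cite{IGPBF} recently settled the conjecture.

\begin{prop}[\cite{IGPBF}]\label{P:DC}
Every measurable $K_2$-free subset of $S^{d-1}$ has measure at most $\kappa_{d,2}$.
\end{prop}

For $k\ge3$, exponentially small bounds go back to Frankl and R\"odl \cite{FR};
see \cite{Zak,GL} for recent quantitative work. These bounds do not identify the
base of the exponential. Our main result gives the exact answer.

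\begin{theorem}\label{T:MAIN}
For every $k\ge3$ there is a $d_0(k)$ such that for $d\ge d_0(k)$, every
measurable $K_k$-free set $A\subseteq S^{d-1}$ satisfies $\pi(A)\le\kappa_{d,k}$.
Equality holds only if $A$ differs from some $D_e$ by a null set.
\end{theorem}

Some lower bound on $d$ is needed: in $H_3$, the belt $\{(x\cdot e)^2<1/3\}$ is
triangle-free and larger than $D_e$. Our proof gives no explicit $d_0(k)$. The
theorem also determines the largest sets containing no homomorphic image of $G$,
whenever $G$ has clique number and chromatic number $k$.

Sidorenko's conjecture would imply that $t(G,d)\ge1$ for bipartite $G$, and a
proof of this special case was asked for in \cite{KLS}. A counterexample to the
general conjecture has since been announced \cite{OAI}. In $H_d$, a stronger
statement is true.

\begin{theorem}\label{T:SID}
If $G$ is a $d$-sparse bipartite graph and $G'$ is a spanning subgraph, then
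$t(G,d)\ge t(G',d)$. In particular, $t(G,d)\ge1$.
\end{theorem}

Theorem \ref{T:MAIN} is proved by induction on $k$, starting from Proposition
\ref{P:DC}. We compare a largest set with a double cap at increasing precision.

\medskip\noindent{\it Prescribing inner products.}
Sets of exponentially small measure realize prescribed inner products whenever
a certain matrix is positive definite. We move the inner products in small steps
by maximizing entropy; passing to well concentrated pieces in this way is
related to the decompositions of Eldan \cite{Eld}. This locates the cap up to an
angle $o(1)$.

\medskip\noindent{\it Transport and Gaussian comparison.}
A variational choice of the center, together with Talagrand's transport
inequality, improves the angle to $O(1/d)$. At that scale the problem becomes
Borell's reverse hypercontractivity \cite{Bor}. That this inequality improves
for even or centered functions was discovered by Nakamura and Tsuji \cite{NT};
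see also \cite{CFL}. We prove the form we need by Lehec's method \cite{Leh}.

\medskip\noindent{\it Perturbation.}
Once the set is close to a cap in measure, a second order computation shows that
every deviation is a loss.

\section{Preliminaries}

\subsection{Notation}

Fix $k\ge3$, and put $\rho=1/(k-1)$, $\alpha=1/(k-2)$ and $n=d-1$. Asymptotic
notation refers to the dimension tending to infinity, and we pass to
subsequences freely. Constants in $\lesssim$ and $O(\cdot)$ may depend on $k$ and
on parameters declared fixed. The uniform probability measure on any sphere is
denoted by $\pi$, and $\Ent(\mu)$ is relative entropy with respect to it.

If $A$ is $K_k$-free, then so is $A\cup-A$. So we consider symmetric Borel sets,
measured by $\sigma=\pi/\kappa_{d,k}$. Given a {\it pole} $e$, we identify such a
set with its part in the hemisphere $x\cdot e>0$, and write
$x=(\cos\phi)e+(\sin\phi)w$ with $w\in S^{n-1}\subset e^\perp$. Let $u=u(\phi)$ be
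the $\sigma$-measure of the double cap of angular radius $\phi$. We call
$z=\log u$ the {\it height} of $x$. Then
\[
d\sigma=du\,d\pi(w),\qquad D_e=\{u<1\}.
\]
We write $A_u=\{w:(u,w)\in A\}$. At $u=1$ we have $\cot^2\phi=\rho$. Since
$du/d\phi$ is proportional to $\sin^{n-1}\phi$,
\begin{equation}\label{E:COT}
\frac{d\log\cot\phi}{dz}\le-\frac1n\ \text{ always},\qquad
\frac{d\log\cot\phi}{dz}=-\frac{k+o(1)}d\ \text{ if } z=o(d).
\end{equation}

\subsection{Averaging operators}

For $|r|<1$, let $(\Rb_rf)(w)$ be the average of $f$ over
$\{w'\in S^{n-1}:w\cdot w'=r\}$. On spherical harmonics of degree $l$, it is
multiplication by the normalized Gegenbauer polynomial $P_l(r)$. Norms without
subscripts are $L^2$ norms or the corresponding operator norms. We set $p=1.26$.

\begin{lemma}\label{L:R}
{\rm(a)} For fixed $r$, $P_l(r)\to r^l$ uniformly in $l$.

{\rm(b)} $\|\partial_r^j\Rb_r\|\lesssim(1-r^2)^{-2j}$ for $j\le3$.

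{\rm(c)} $\|\Rb_r\|_{p\to2}\lesssim\max\big(1,\frac{3}{4(1-r^2)}\big)^{0.3n}$.
\end{lemma}

\begin{proof}
By Laplace's formula, $P_l(r)=\E(r+i\sqrt{1-r^2}\,\xi)^l$, where $\xi$ is a
coordinate of a random point of $S^{n-2}$. The modulus $q$ of the base satisfies
$1-q^2=(1-r^2)(1-\xi^2)$. Since $\xi\to0$ in probability, we get (a).
Differentiating, and using $l^jq^{l-j}\lesssim(1-q)^{-j}$ for $l\ge j$, we get (b).

Lieb's sharp Hardy--Littlewood--Sobolev inequality, in the form given by Beckner
\cite{Bec}, says that $\sum_l\E(\beta^l)\|f_l\|^2\le\|f\|_p^2$. Here $f_l$ is the
degree $l$ component of $f$, and $\beta$ has the beta distribution with
parameters $(n-1)(1-1/p)$ and $(n-1)(2/p-1)$. Its mean is $p-1>1/4$, so
$\Pr(\beta\ge1/4)\ge1/2$ for large $n$. Rescaling $1-\beta$ gives
$\Pr(\beta\ge y)\ge\frac12(4(1-y)/3)^{0.6n}$ for $y\ge1/4$. As
$\E\beta^l\ge q^{2l}\Pr(\beta\ge q^2)$, the multiplier $q^l$ has $p\to2$ norm at
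most $\sqrt2\max(1,\frac3{4(1-q^2)})^{0.3n}$. Now (c) follows from
$|P_l(r)|\le\E q^l$ and $\E(1-\xi^2)^{-0.3n}\lesssim1$.
\end{proof}

\subsection{Degrees}

Let $\deg(x)$ be the measure of $A\cap x^\perp$ in the unit sphere of $x^\perp$,
divided by $\kappa_{d-1,k-1}$. If $A$ is $K_k$-free and $x\in A$, then
$A\cap x^\perp$ is $K_{k-1}$-free. By the induction hypothesis,
\begin{equation}\label{E:DEG}
\deg(x)\le1\qquad(x\in A).
\end{equation}
Two points $(u,w)$ and $(v,w')$, with angles $\phi$ and $\phi'$, are orthogonal
exactly when $w\cdot w'=-r$, where $r=r(u,v)=\cot\phi\cot\phi'$. Hence
\[
\deg(u,w)=\int(\Kb(u,v)\one_{A_v})(w)\,dv,
\]
\[
\Kb(u,v)=\Lambda(u,v)\Rb_{-r},\qquad
\Lambda(u,v)=c_d\frac{(1-r^2)_+^{(n-3)/2}}{\sin\phi\sin\phi'},
\]
for a constant $c_d$. For $A=D_e$, the degree is
$\Theta(u)=\int_0^1\Lambda(u,v)\,dv$. This function is nondecreasing, and
$\Theta(1)=1$.

\begin{lemma}\label{L:K}
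Fix $0<\eta<1<T$. In operator norm,
\[
\Kb(u,v)-(1+\alpha)(uv)^\alpha\Rb_{-\rho}\to0.
\]
This holds uniformly on $[\eta,T]^2$ together with all derivatives of order at
most $3$, and uniformly on $[\eta,T]\times(0,T]$ together with two derivatives in
$u$. In particular, $\Theta(u)\to u^\alpha$ in $C^2[\eta,T]$.
\end{lemma}

\begin{proof}
On the square, $d\cdot(r-\rho)\to-k\rho\log(uv)$ with all derivatives. Since
$k\rho^2/(1-\rho^2)=\alpha$, we get $\Lambda/\Lambda(1,1)\to(uv)^\alpha$ with all
derivatives. Lemma \ref{L:R}(b) controls the factor $\Rb_{-r}$. For $v<\eta$,
$\sin\phi'$ is bounded below where $r<1$, and the $u$-derivatives of $r$ are
$O(1/d)$. So for $j\le2$, Lemma \ref{L:R}(b) and \eqref{E:COT} give
\[
\frac{\|\partial_u^j\Kb\|}{\Lambda(1,1)}\lesssim
\Big(\frac{(1-r^2)_+}{1-\rho^2}\Big)^{n/2-6}\lesssim v^c
\]
for some $c>0$. This takes care of small $v$. Finally, $\Theta(1)=1$ and
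dominated convergence give $\Lambda(1,1)\to1+\alpha$.
\end{proof}

\section{Prescribing inner products}

In this section we work in $S^{m-1}$, with $m\to\infty$. A {\it solution} for
Borel sets $Y_1,\dots,Y_k$ and targets $b_{ij}\in[-1,1]$ is a choice of
$x_i\in Y_i$ with $x_i\cdot x_j=b_{ij}$ for all $i<j$.

\subsection{From approximate to exact solutions}

\begin{lemma}\label{L:HIT}
For every $\eta>0$ there is a $\delta>0$ such that the following holds for large
$m$. Let $\pi(Y_i)\ge\eta^m$, and let $X_i$ be independent uniform points of
$Y_i$. If, with probability at least $1/2$, $|X_i\cdot X_j-b_{ij}|\le\delta$ for
all $i<j$, then there is a solution.
\end{lemma}

\begin{proof}
Weakening the constants slightly, we may assume that the $Y_i$ are compact. Let
$\nu=m/2-1$. By the Funk--Hecke formula, the eigenvalues of the kernel
$e^{i\tau x\cdot y}$ have moduli
$\Gamma(\nu+1)(2/|\tau|)^\nu|J_{\nu+l}(\tau)|\le(m/|\tau|)^\nu$. Let $\chi$ be the
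characteristic function of $(X_i\cdot X_j)_{i<j}$. Take a largest coordinate
$\tau_{ij}$ of its argument, and condition on all points other than $X_i,X_j$.
This gives $|\chi(\tau)|\le(Cm/|\tau|)^\nu$ with $C=C(\eta,k)$.

So the density $F$ of $(X_i\cdot X_j)$ is $l=\lfloor m/4\rfloor$ times
continuously differentiable, and its $l$-th directional derivatives are
$\lesssim(Cm)^{l+k^2}$. If there is no solution, then $F$ vanishes near $b$ by
compactness. By Taylor's formula,
$F\lesssim(Cm)^{k^2}(Ck\delta m)^l/l!$ on the cube of radius $\delta$ about $b$.
For small $\delta$ this tends to $0$, a contradiction.
\end{proof}

\subsection{Concentrated sets}

The {\it size} of a sequence of sets $Y\subseteq S^{m-1}$ is
$N(Y)=\lim\pi(Y)^{2/m}$. We say that $Y$ is {\it concentrated} with {\it center}
$a=a_m$, if $N(Y)>0$ and for every $\gamma>0$ there is a $c>0$ such that, for
large $m$ and all unit vectors $\xi$,
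\[
\pi\{x\in Y:|\xi\cdot(x-a)|>\gamma\}\le e^{-cm}\pi(Y).
\]
A subset of the same size is concentrated with the same center. The sphere has
center $0$, and the cap $\{x\cdot e\ge s\}$ has center $se$ and size $1-s^2$.
For independent uniform points of concentrated sets, the identity
\begin{equation}\label{E:CONC}
X\cdot X'-a\cdot a'=(X-a)\cdot X'+a\cdot(X'-a')
\end{equation}
shows that $X\cdot X'$ is close to $a\cdot a'$, except with exponentially small
probability.

\begin{lemma}\label{L:STEP}
{\rm(a)} If $N(Y)>0$ and $\eps>0$, then $Y$ has a concentrated subset of size at
least $e^{-\eps}N(Y)$.

{\rm(b)} Let $Y,Y'$ be concentrated, with centers $a,a'$ and sizes $N,N'$. Let
$q,q'>0$, let $\delta>0$ be small, and choose a sign. Then $Y$ and $Y'$ have
concentrated subsets with centers $\tilde a,\tilde a'$ and sizes
$\tilde N,\tilde N'$, such that
$\tilde a\cdot\tilde a'=a\cdot a'\pm\delta+o(1)$ and
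\[
q\log\frac{\tilde N}{N}+q'\log\frac{\tilde N'}{N'}\ge
-2\delta\sqrt{\frac{qq'}{NN'}}-O(\delta^2).
\]
This is uniform for $q,q',N,N'$ in compact subsets of $(0,\infty)$. In both
parts, each new center lies in the convex hull of the old set.
\end{lemma}

\begin{proof}
For a probability measure $\mu$ on $Y$, let $a(\mu)$ be its barycenter, and let
$N(\mu)=e^{-2\Ent(\mu)/m}\le\pi(Y)^{2/m}$. All maxima below exist, since densities
of bounded entropy are weakly compact in $L^1$.

Suppose that $\mu$ maximizes $q\log N(\mu)+\eps|a(\mu)|^2+\int\psi\,d\mu$ for some
bounded $\psi$. It remains a maximizer if $|a|^2$ is replaced by its tangent at
$a(\mu)$. By the Gibbs variational principle, the modified functional of
$\tilde\mu$ is a constant minus $(2q/m)\Ent(\tilde\mu|\mu)$. Hence
$\eps|a(\tilde\mu)-a(\mu)|^2\le(2q/m)\Ent(\tilde\mu|\mu)$ for all $\tilde\mu$.
Taking for $\tilde\mu$ the measure $\mu$ conditioned on a halfspace, we get
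\begin{equation}\label{E:SUBG}
\mu\{\xi\cdot(x-a(\mu))\ge\gamma\}\le e^{-\eps\gamma^2m/(2q)}.
\end{equation}
If $\Ent(\mu)=O(m)$, then by Markov's inequality one of the sets
$\{e^j\le d\mu/d\pi<e^{j+1}\}$ with $-m\le j\le\Ent(\mu)+2$ has $\mu$-measure
$\gtrsim m^{-2}$. This set is concentrated with center $a(\mu)$, and has size at
least $\lim N(\mu)$. Taking $q=1$ and $\psi=0$ proves (a).

For (b), let $b=a\cdot a'\pm\delta$ and
$\lambda=2\sqrt{qq'/(NN')}\,(1+C\delta)$, where $C$ is a large constant and
$C\delta\le1$. Over measures $\mu$ on $Y$ and $\mu'$ on $Y'$, maximize
\[
q\log N(\mu)+q'\log N(\mu')+\delta^2\big(|a(\mu)|^2+|a(\mu')|^2\big)
-\lambda\,\E|X\cdot X'-b|,
\]
where $X\sim\mu$ and $X'\sim\mu'$ are independent. Comparison with the uniform
measures gives
\[
q\log(N(\mu)/N)+q'\log(N(\mu')/N')\ge-\lambda\delta-2\delta^2-o(1).
\]
Both terms are at most $o(1)$, so each is $O(\delta)$, with a constant independent
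of $C$. Thus we can choose $C$ so that
\begin{equation}\label{E:LAM}
\lambda\lim\sqrt{N(\mu)N(\mu')}>2\sqrt{qq'}.
\end{equation}
The first part of the proof applies to each of $\mu$ and $\mu'$. It remains to
show that $a(\mu)\cdot a(\mu')-b\to0$.

Suppose not. By \eqref{E:SUBG} and \eqref{E:CONC}, $Z=X\cdot X'-b$ has a fixed
sign, except with exponentially small probability. Let $Q$ be the covariance
matrix of $\mu$, let $S=(Q+m^{-4}I)^{1/2}$, and let
$f(x)=S^{-1}(x-a(\mu))$. Define $Q',S',f'$ similarly. Perturb the measures to
$(1+tf_j)\mu$ and $(1+t'f_j')\mu'$. Since $\E f_j^2,\E f_j'^2\le1$, the second
order condition at the maximum gives
$\lambda\big|\E(|Z|f_jf_j')\big|\le2\sqrt{qq'}/m$. Sum over $j$. As
$\E(f\cdot f')^2\le m$, replacing $|Z|$ by $\pm Z$ costs only $o(1)$. Therefore
\[
\frac{2\sqrt{qq'}}\lambda+o(1)\ge\E(Z\,f\cdot f')=\tr(SS')-o(1)
\ge m(\det S\det S')^{1/m}-o(1).
\]
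Multiply $X$ by an independent uniform element of $[1-m^{-2},1+m^{-2}]$. The
product has covariance at most $S^2$, and its differential entropy is
$\frac m2\log(2\pi eN(\mu)/m)+O(\log m)$. Gaussians maximize entropy, so
$m(\det S)^{2/m}\ge N(\mu)-o(1)$. The same holds for $S'$, contradicting
\eqref{E:LAM}.
\end{proof}

\begin{prop}\label{P:SOLVE}
Let $Y_i$ be concentrated, with centers $a_i$ and sizes $N_i$, and let
$\Delta_{ij}=\lim|a_i\cdot a_j-b_{ij}|$. If the matrix with diagonal entries $N_i$
and other entries $-\Delta_{ij}$ is positive definite, then there is a solution
for infinitely many $m$.
\end{prop}

\begin{proof}
A positive definite matrix with nonpositive off-diagonal entries maps some
positive vector $\omega$ to a positive vector. So the numbers
$R_i=N_i-\sum_{j\ne i}\Delta_{ij}\omega_j/\omega_i$ are positive. Let
$\Psi=\sum_i1/R_i$. We keep $\omega$ fixed and repeatedly pass to subsets.

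Suppose that $\Delta_{ij}>\delta$. First restrict $Y_i$ to its points with
$|a_l\cdot(x-a_i)|=o(1)$ for all $l$, keeping at least half of its measure. Do
the same with $Y_j$. Then apply Lemma \ref{L:STEP}(b) with $q=N_i/R_i^2$ and
$q'=N_j/R_j^2$, to decrease $\Delta_{ij}$ by $\delta$. The other $\Delta$'s do not
change, by the convex hull assertion. The sizes change by $O(\delta)$, and
$\tilde N-N\ge N\log(\tilde N/N)$. Hence $\Psi$ increases by at most
\[
\delta\Big(\frac2{R_iR_j}-\frac{\omega_j}{\omega_iR_i^2}
-\frac{\omega_i}{\omega_jR_j^2}\Big)+O(\delta^2)\le O(\delta^2).
\]
The constants are uniform as long as $\Psi$ is at most twice its initial value,
since $N_i\ge R_i\ge1/\Psi$. For small $\delta$, this remains true through the
$O(1/\delta)$ steps needed to make every $\Delta_{ij}\le\delta$. At the end, the
sizes are bounded below independently of $\delta$. Now \eqref{E:CONC} and Lemma
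\ref{L:HIT} give a solution.
\end{proof}

\section{Locating the cap}

Suppose that Theorem \ref{T:MAIN} fails for $k$, with $k\ge3$ minimal. Then for
infinitely many $d$ there is a symmetric $K_k$-free Borel set $A$ with
$\sigma(A)=1$ that is not a double cap up to a null set. (From a set of larger
measure, take a nowhere dense subset of measure $1$.) We fix these sets in this
section and the next. They satisfy \eqref{E:DEG}, and $N(A)=1-1/k$.

\subsection{Heights of order $d$}

Put $s_0=k^{-1/2}$. Call a sequence of poles $e$ {\it good}, if
$A\cap\{x\cdot e\ge s_0-o(1)\}$ has size $1-1/k$.

\begin{lemma}\label{L:MACRO}
Good poles exist. If $e$ is good and $0<s<s_0$ is fixed, then
$\sigma(A\cap\{|x\cdot e|\le s\})\le(s/s_0+o(1))^d$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:STEP}(a), $A$ has a concentrated subset of size
$N\ge e^{-\eps}(1-1/k)$, with some center $a$. Apply Proposition \ref{P:SOLVE} to
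$k$ copies of it, with targets $0$. There is no solution, so
$N\le(k-1)\lim|a|^2$. Thus $\lim|a|^2\ge e^{-\eps}/k$. Take $e=a/|a|$, and let
$\eps\to0$ along a diagonal subsequence.

If $e$ is good, then the set in the definition is concentrated with center
$s_0e$. Apply Proposition \ref{P:SOLVE} to $k-1$ copies of it and a concentrated
subset of $A\cap\{|x\cdot e|\le s\}$ of size $N_1$. The matrix is positive
definite if $N_1>(k-1)s^2$. So $N_1\le(s/s_0)^2(1-1/k)$, and Lemma
\ref{L:STEP}(a) finishes the proof.
\end{proof}

\subsection{Intermediate heights}

We use Talagrand's inequality on the sphere \cite{OV}: a measure $\mu$ on
$S^{n-1}$ can be coupled with $\pi$ so that the mean square distance is at most
$2\Ent(\mu)/(n-2)$.

\begin{lemma}\label{L:MESO}
Let $L\to\infty$ and $L=o(d)$, and take any poles. Let $\nu_1,\dots,\nu_k$ be
probability measures on $A\cap\{z\le L\}$, with densities at most $e^{O(L)}$ with
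respect to $\sigma$. Under $\nu_i$, let $\mu_i$ be the law of $w$, and let
$\bar z_i$ be the mean height.

{\rm(a)} If the $\nu_i$ are equal and $\mu_1$ has barycenter $0$, then
$k\bar z_1\le2\Ent(\mu_1)+o(L)$.

{\rm(b)} If $\Ent(\mu_i)=O(1)$ for $i\ge2$, then
$k\sum_i\bar z_i\le\Ent(\mu_1)+o(L)$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails by $\eps L$. Let $s=KL/d$, where $K$ is a large
constant to be chosen last. For $(z_i,w_i)\sim\nu_i$, choose $\zeta_i$ uniformly
subject to $\zeta_i\cdot w_i=\sqrt{1-s}$, and write
\[
w_i=\sqrt{1-s}\,\zeta_i+\sqrt s\,y_i,\qquad y_i\perp\zeta_i.
\]
The law of $\zeta_i$ has entropy at most $\Ent(\mu_i)=O(L)$.

We couple these $k$ experiments as follows. Take a randomly rotated regular
simplex $g_1,\dots,g_k\in S^{n-1}$, so that $g_i\cdot g_j=-\rho$ and
$\sum g_i=0$. Independently for each $i$, draw $\zeta_i$ given $g_i$ from
Talagrand's coupling, and then draw $(z_i,y_i)$ given $\zeta_i$. Put
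$U_i=\zeta_i-g_i$, so that $\E|U_i|^2\le2\Ent(\mu_i)/(n-2)$.

In case (a) we use the same coupling for all $i$. Then $\E U_i=0$, and Lemma
\ref{L:R}(a) gives $\E(U_i\cdot U_j)\le(\rho+o(1))\E|U_1|^2$ for $i\ne j$. So
$d\,\E|\sum U_i|^2\le4k\Ent(\mu_1)+o(L)$. In case (b),
$d\,\E|\sum U_i|^2\le2\Ent(\mu_1)+o(L)$. In both cases, the variable
\[
W=2k\sum_iz_i-d\,\Big|\sum_iU_i\Big|^2
\]
has $\E W\ge\eps L$. Since $W\le2k^2L$, we have $W\ge\eps L/2$ with probability
at least $\eps/(4k^2)$.

The following estimates hold with probability as close to $1$ as we wish, with
constants independent of $K$. The density bound gives $z_i=O(L)$. Given $g_j$,
the vector $g_i+\rho g_j$ has uniformly random direction orthogonal to $g_j$,
independently of $U_j$ and $y_j$. Also $g_j\cdot U_j=-|U_j|^2/2$. Hence
\begin{equation}\label{E:ZZ}
\zeta_i\cdot\zeta_j+\rho=O(L/d).
\end{equation}
By the chain rule, the conditional law of $y_j$ given all the $g$'s and $\zeta$'s
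has entropy $O(L)$ on average. By the entropy inequality and concentration on
the sphere, $y_j\cdot\xi=O(|\xi|\sqrt{L/d})$ for any vector $\xi$ determined by
those variables. Using also $g_j\cdot y_j=-U_j\cdot y_j$, we get
\begin{equation}\label{E:ZY}
\zeta_i\cdot y_j=O(d^{-1/2}+L/d).
\end{equation}
Let $F\subset e^\perp$ be a $k$-dimensional subspace containing the $\zeta_i$ and
determined by them. The projection $y_i^F$ has length $o(1)$. Condition further
on $z_i$ and $y_i^F$. By the chain rule again, the direction of $y_i-y_i^F$ in
the unit sphere of $e^\perp\cap F^\perp$ has conditional entropy $O(L)$. So the
set $Y_i$ of directions that yield a point of $A$ has measure at least
$e^{-O(L)}$. For each $d$, fix an outcome with all these properties and with
$W\ge\eps L/2$. The $Y_i$ are concentrated, with center $0$ and size $1$.

The resulting $k$ points are orthogonal exactly when
$y_i\cdot y_j=-\rho+E_{ij}$ for $i\ne j$, where
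\begin{align*}
sE_{ij}={}&(\rho-\cot\phi_i\cot\phi_j)-(1-s)(\zeta_i\cdot\zeta_j+\rho)\\
&-\sqrt{s(1-s)}\,(\zeta_i\cdot y_j+\zeta_j\cdot y_i).
\end{align*}
These numbers are determined by the data already fixed. By \eqref{E:COT}, the
first term is $k\rho(z_i+z_j)/d+o(L/d)$. By \eqref{E:ZY}, the last is $o(L/d)$.
Together with \eqref{E:ZZ} and
$\sum_{i\ne j}(\zeta_i\cdot\zeta_j+\rho)=|\sum U_i|^2$, this gives
\[
|E_{ij}|\le\frac CK,\qquad
\sum_{i\ne j}E_{ij}\ge\frac{W-o(L)}{KL}\ge\frac\eps{3K},
\]
with $C$ independent of $K$. The matrix with diagonal $1$ and other entries
$-\rho$ is positive semidefinite, and its kernel is spanned by the all-ones
vector. Adding $E$ raises its smallest eigenvalue to at least
$\eps/(3kK)-O(K^{-2})$. For large $K$ this is positive, and $-\rho+E_{ij}<0$.
Since $y_i^F=o(1)$, the targets for the sets $Y_i$ are $-\rho+E_{ij}+o(1)$.
Proposition \ref{P:SOLVE} now gives $k$ orthogonal points in $A$, a contradiction.
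\end{proof}

\subsection{Bounded heights}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. Let
$\Pb f(x)=\E f(-\rho x+\sqrt{1-\rho^2}\,X)$, where $X\sim\gamma$.

\begin{lemma}\label{L:GAUSS}
Let $M\ge0$ be bounded, let $\bar M=\int M\,d\gamma>0$, and suppose that
$\mu=M\gamma/\bar M$ has barycenter $0$. Then
\[
\int\log\Big(M^{\frac\alpha{1+\rho}}\,\Pb\big(M^{\frac{1+\alpha}{1+\rho}}\big)\Big)d\mu
\ge\frac{\log\bar M}{1-\rho}.
\]
\end{lemma}

\begin{proof}
Let $h=\Ent(\mu|\gamma)$. We use the F\"ollmer drift \cite{Leh}. This is an
adapted functional $a_t$ of a Brownian motion $B$, such that
$B_1+\int_0^1a_t\,dt$ has law $\mu$, $\frac12\E\int|a_t|^2dt=h$, and $\E a_t$ is
the barycenter of $\mu$. Let $a_t'$ be the same functional of a Brownian motion
$B'$ having correlation $-\rho$ with $B$. Expanding in Wiener chaos,
\[
\E(a_t\cdot a_t')=\sum_{l\ge1}(-\rho)^l\|a_t^{(l)}\|^2\le\rho^2\,\E|a_t|^2.
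\]
The two endpoints form a coupling of $\mu$ with itself. By Girsanov's theorem,
its entropy relative to the law of $(B_1,B_1')$ is at most
\[
h'=\E\int_0^1\frac{|a_t|^2+|a_t'|^2+2\rho\,a_t\cdot a_t'}{2(1-\rho^2)}\,dt
\le\frac{2(1+\rho^3)}{1-\rho^2}\,h.
\]
Apply the Gibbs variational principle to the conditional laws in this coupling.
We have $\int\log M\,d\mu=h+\log\bar M$ and $(1+2\alpha)/(1+\rho)=1/(1-\rho)$. So
the integral in the lemma is at least
\[
\frac{h+\log\bar M}{1-\rho}-(h'-h)\ge\frac{\log\bar M}{1-\rho}
+\frac{\rho(1-\rho-2\rho^2)}{1-\rho^2}\,h.
\]
The last term is nonnegative, since $\rho\le1/2$.
\end{proof}

\subsection{Choosing the pole}

Let $g(\phi)$ be the multiple of $\int_0^\phi u^\rho\,d\phi$ that equals $1$ at
$u=1$. Then $g=(1+o(1))u^\rho$ for $z=o(d)$, and $g\le(1+o(1))u^\rho$ for
$u\le1$. For $\lambda<1$ with $\log(1/\lambda)=o(d)$, define
\[
J(\lambda)=\max_e\int_A(1-\lambda g)_+\,d\sigma.
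\]
For a maximizing pole, put $B=A\cap\{\lambda g<1\}$ and
$V=\int_Bu^\rho\,d\sigma$. The gradient of $\phi$ with respect to $e$ is $-w$, so
the first order condition is
\begin{equation}\label{E:CENTER}
\int_Bu^\rho\,w\,d\sigma=0.
\end{equation}
Let $V_0=1/(1+\rho)$, the value of $V$ for the double cap.

\begin{lemma}\label{L:V}
{\rm(a)} If $\lambda\to0$, then $V\le\lambda^{-o(1)}$.

{\rm(b)} If $\lambda$ stays bounded away from $0$, then $V\le V_0+o(1)$.
\end{lemma}

\begin{proof}
We may assume that $V\ge V_0$. Let $M(w)=(1+\rho)\int u^\rho\one_B(u,w)\,du$.

(a) Let $L\sim\rho^{-1}\log(1/\lambda)$ be the height at which $\lambda g=1$. By
\eqref{E:CENTER}, Lemma \ref{L:MESO}(a) applies to
$\nu=u^\rho\one_B\,\sigma/V$. Given $w$, the height has density
$\lesssim e^{(1+\rho)z}/M(w)$, so $\E((1+\rho)z\mid w)\ge\log M(w)-O(1)$. Hence
\[
0\le\Ent(\mu)\le(1+\rho)\bar z-\log V+O(1).
\]
If $\bar z<0$, then $V=O(1)$. Otherwise,
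$(1+\rho)\bar z\le k\bar z/2\le\Ent(\mu)+o(L)$, and so $\log V\le o(L)$.

(b) Now $u\le T$ on $B$ for a fixed $T$. Let $X(w)$ be the essential supremum of
$\{u:(u,w)\in B\}$. Then $X\ge M^{1/(1+\rho)}$. Since $\alpha\ge\rho$, we also have
\[
(1+\alpha)\int v^\alpha\one_B(v,w)\,dv\ge M(w)^{(1+\alpha)/(1+\rho)}.
\]
Apply \eqref{E:DEG} at points with $u$ tending to $X(w)$, and use Lemma
\ref{L:K}. The error is uniform in $u\in[\eta,T]$, because a supremum over $u$ is
bounded by integrals of the function and its derivative. We get
\begin{equation}\label{E:M}
M^{\frac\alpha{1+\rho}}\,\Rb_{-\rho}\big(M^{\frac{1+\alpha}{1+\rho}}\big)\le1+\psi,
\qquad\|\psi\|\to0.
\end{equation}
Where $X<\eta$, this is trivial for a small fixed $\eta$.

Extend $M$ to $\R^n$, constant on rays. On such functions, $\Pb$ is a mixture of
operators $\Rb_r$, with $r\to-\rho$ in probability. So by Lemma \ref{L:R}(b),
\eqref{E:M} also holds for $\Pb$, in $L^2(\gamma)$. By \eqref{E:CENTER}, Lemma
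\ref{L:GAUSS} applies. As $\mu$ has bounded density, it gives
$\log\bar M\le o(1)$. Since $\bar M=V/V_0$, we are done.
\end{proof}

\begin{prop}\label{P:NEAR}
There are poles for which $B=A\cap\{u<6/5\}$ satisfies \eqref{E:CENTER} and
$\sigma(B\triangle D_e)\to0$.
\end{prop}

\begin{proof}
By Lemma \ref{L:MACRO}, for good poles all but $o(1)$ of $A$ lies below some
height $o(d)$. So $J(\lambda_0)=1-o(1)$ for some $\lambda_0\to0$ with
$\log(1/\lambda_0)=o(d)$. The function $J$ is convex, and $-\int_Bg\,d\sigma$ is a
subgradient. This integral is $(1+o(1))V+o(1)$. By Lemma \ref{L:V}, it is
$\lesssim\lambda^{-1/2}$ uniformly for $\lambda\ge\lambda_0$, and at most
$V_0+o(1)$ for each fixed $\lambda$. Dominated convergence gives
$J(\lambda)\ge1-\lambda V_0-o(1)$ when $\lambda$ is bounded away from $0$.

Choose $\lambda$ so that $\lambda g=1$ at $u=6/5$. Then
$\sigma(B)\ge1-\lambda(V_0-V)-o(1)$. On the other hand,
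\[
\sigma(B)=1-(V_0-V)-I,\qquad I=\int_{B\triangle D_e}|1-u^\rho|\,d\sigma.
\]
So $I+(1-\lambda)(V_0-V)\le o(1)$. Lemma \ref{L:V}(b) implies that $I\to0$, and
the assertion follows.
\end{proof}

\section{Perturbing the cap}

Fix the poles given by Proposition \ref{P:NEAR}. Let $T=6/5$, and put
\[
h=\one_B-\one_{D_e},\qquad h_v=h(v,\cdot),\qquad
\eps^2=\int|u-1|\,|h|\,d\sigma.
\]
Then $\eps\to0$. Also $\eps>0$, since otherwise $\sigma(A)=1$ would make $A$ a
double cap up to a null set.

\subsection{Distant points}

\begin{lemma}\label{L:FAR}
$\sigma(A\setminus B)=o(\eps^2)$.
\end{lemma}

\begin{proof}
For $j\ge1$, let $S_j$ be the measure of the part of $A\setminus B$ with heights
in $(j-1,j]$. We first show that
\begin{equation}\label{E:S1}
S_j\lesssim e^{-1.9j}.
\end{equation}
It suffices to prove that $S_j\le e^{-(k-1-o(1))j}$ along any sequence
$j\to\infty$.

If $j=o(d)$, we may assume that $S_j\ge e^{-kj}$. Apply Lemma \ref{L:MESO}(b)
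with $L=j$, with $\nu_1$ uniform on this part, and with the other $\nu_i$ uniform
on $A\cap D_e$. As $\Ent(\mu_1)\le j-\log S_j$, we get the required bound.

If $j/d\to y>0$, then the points concerned have $|x\cdot e|\to s$, where
$(s/s_0)^2=k-(k-1)e^{2y}\le e^{-2(k-1)y}$. The poles are good, so Lemma
\ref{L:MACRO} gives the bound. This proves \eqref{E:S1}.

Next, fix $u\ge T$. We have $\Theta(u)\ge\Theta(T)\to T^\alpha>1$. So by
\eqref{E:DEG}, every $w\in A_u$ satisfies
\begin{equation}\label{E:HOLE}
\frac1{\Theta(u)}\int_0^1(\Kb(u,v)|h_v|)(w)\,dv\gtrsim1.
\end{equation}
Let $r_1=r(u,1)\le1/2$. The values $\Lambda(u,v)$ for $v\in[1/2,1]$ are
comparable, uniformly in $u$. Hence for $v\le1$,
\[
\frac{\Lambda(u,v)}{\Theta(u)}\lesssim\frac1{\sin\phi'}
\Big(\frac{(1-r^2)_+}{1-r_1^2}\Big)^{(n-3)/2},\qquad r\ge r_1.
\]
This has two consequences. First, \eqref{E:HOLE} remains true if we integrate
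only up to $1-\eta$, for a small constant $\eta$. Second, by Lemma \ref{L:R}(c),
$\|\Kb(u,v)\|_{p\to2}\lesssim\Theta(u)/\sin\phi'$. Every fixed power of
$1/\sin\phi'$ has bounded integral over $0<v<1$. So by the inequalities of
Chebyshev, Minkowski and H\"older,
\[
\pi(A_u)^{1/2}\lesssim\int_0^{1-\eta}\frac{\|h_v\|_1^{1/p}}{\sin\phi'}\,dv
\lesssim\eps^{2/p}.
\]
Thus $S_j\lesssim e^j\eps^{4/p}$. Taking the geometric mean of this bound and
\eqref{E:S1}, with weights $0.64$ and $0.36$, we get
$S_j\lesssim e^{-0.04j}\eps^{2.03}$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{The second order computation}

\begin{proof}[Proof of Theorem \ref{T:MAIN}]
In this proof, $\E$ is the average over $w$. Let $f_0=\int h_v\,dv$ and
$f=\int v^\rho h_v\,dv$. By Lemma \ref{L:FAR},
\begin{equation}\label{E:MEAN}
\E f_0=\sigma(B)-1=o(\eps^2).
\end{equation}
On each ray, the positive and negative parts of $h$ have integrals at most
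$(2\int|v-1||h_v|\,dv)^{1/2}$. So $\|f_0\|^2\le2\eps^2$ and $\|f\|^2\le2T\eps^2$.
Also $\int|v-1|\,\|h_v\|\,dv\lesssim\eps$ by Cauchy--Schwarz, since $h^2=|h|$. It
follows that for any family of operators $\Lb(v)$,
\begin{equation}\label{E:L}
\Big\|\int\Lb(v)h_v\,dv\Big\|\lesssim\eps\Big(\|\Lb(1)\|
+\sup_v\frac{\|\Lb(v)-\Lb(1)\|}{|v-1|}\Big).
\end{equation}

For $1/2\le u\le T$, define
\[
Y(u,\cdot)=\frac1{\Theta(u)}\int_0^T\Kb(u,v)h_v\,dv,\qquad
Y_0=Y(1,\cdot),\qquad Y_1=\sup_u|\partial_uY|.
\]
Then $\deg\ge\Theta(u)(1+Y)$. By Lemma \ref{L:K}, $\Kb(u,v)/\Theta(u)$ is
asymptotic to $(1+\alpha)v^\alpha\Rb_{-\rho}$, which does not depend on $u$.
Applying \eqref{E:L} to the difference and to its first two $u$-derivatives, we
get
\[
\|Y_1\|=o(\eps),\qquad
\Big\|Y_0-(1+\alpha)\Rb_{-\rho}\int v^\alpha h_v\,dv\Big\|=o(\eps).
\]
The function $\int(v^\alpha-v^\rho)h_v\,dv$ is bounded, with $L^1$ norm
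$O(\eps^2)$. So its $L^p$ norm is $o(\eps)$, and by Lemma \ref{L:R}(c) we may
replace $\int v^\alpha h_v\,dv$ by $f$. The mean of $f$ is $O(\eps^2)$, and its
degree $1$ component vanishes by \eqref{E:CENTER}. Lemma \ref{L:R}(a) now gives
\begin{equation}\label{E:Y2}
\|Y_0\|^2\le\big(2T(1+\alpha)^2\rho^4+o(1)\big)\eps^2.
\end{equation}
Furthermore, $\E Y_0=\int\Lambda(1,v)\,\E h_v\,dv$. The function $h_v$ has the
sign of $v-1$, and $(v^\alpha-1)/(v-1)\ge\alpha/T$ on $(0,T]$. By Lemma \ref{L:K}
and \eqref{E:MEAN},
\begin{equation}\label{E:Y1}
\E Y_0\ge\big(\alpha(1+\alpha)/T-o(1)\big)\eps^2.
\end{equation}

Let $X(w)$ be the essential supremum of $\{u:(u,w)\in B\}$, so that
$f_0\le X-1$. Suppose first that $X\ge1/2$, and write $Y=Y(X,w)$. For almost
every such $w$, \eqref{E:DEG} gives $\Theta(X)(1+Y)\le1$. The inverse of the map
$u\mapsto1/\Theta(u)-1$ on $[1/2,T]$ converges in $C^2$ to
$y\mapsto(1+y)^{-(k-2)}$. So Taylor's formula gives
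\[
X-1\le-bY+CY^2,\qquad b\to k-2,\quad C\to\tfrac12(k-2)(k-1)T^3.
\]
This also holds when $Y$ lies to the left of the range of that map, since the
right side is decreasing for $Y<0$.

We have $|Y-Y_0|\le|X-1|Y_1$. If $X\le1$, then $|X-1|\le|f_0|$. If $X>1$, then
$X-1\lesssim|Y|\le|Y_0|+Y_1$. Hence replacing $Y$ by $Y_0$ causes an error of
mean $o(\eps^2)$. Where $X<1/2$, the inequality with $Y_0$ holds automatically,
because $b^2/(4C)<1/2$. Averaging over $w$, and using \eqref{E:Y2} and
\eqref{E:Y1}, we get
\[
\E f_0\le-b\,\E Y_0+C\|Y_0\|^2+o(\eps^2)
\le-(1+\alpha)\Big(\frac1T-T^4\rho^2-o(1)\Big)\eps^2.
\]
Since $1/T-T^4/4>0.3$, this contradicts \eqref{E:MEAN}.
\end{proof}

\section{Bipartite graphs}

Let $G=(U\cup W,E)$ be bipartite and $d$-sparse. By \cite{KLS},
\[
t(G,d)=\int\prod_{v\in W}s(x_{N(v)})\,d\pi^U(x),
\]
where $s(x_1,\dots,x_m)$ is the probability density proportional to
$\det(x_i\cdot x_j)^{-1/2}$. Let $p_0$ be the density at $0$ of the inner product
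of two random unit vectors. For a random unit vector $y$, the density of
$(x_i\cdot y)_{i\le m}$ at $0$ is $p_0^m\,s(x_1,\dots,x_m)$. So
$p_0^{|E|}\,t(G,d)=\E\prod_{uv\in E}\delta(x_u\cdot x_v)$, where $\delta$ is the
Dirac delta and we integrate over the nodes in $W$ first. The proof below uses
Fourier positivity, as in Lovett's correlation inequality for multilinear
equations over finite fields \cite{Lov}.

\begin{proof}[Proof of Theorem \ref{T:SID}]
It suffices to treat the deletion of one edge $ab$, with $a\in U$ and $b\in W$.
Let $E'=E\setminus\{ab\}$, and let the $X_v$ be independent standard Gaussian
vectors in $\R^d$. Put
\begin{align*}
Z&=\E\Big(\delta(X_a\cdot X_b)\prod_{uv\in E'}\delta(X_u\cdot X_v)\Big),\\
Z'&=\E\Big(\frac{p_0}{|X_a||X_b|}\prod_{uv\in E'}\delta(X_u\cdot X_v)\Big).
\end{align*}
By homogeneity, $Z=c\,t(G,d)$ and $Z'=c\,t(G',d)$, with the same factor
$c=p_0^{|E|}\prod_v\E|X_v|^{-\deg_G(v)}$. This is finite, since all degrees are
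below $d$.

Define $Z_\eps$ and $Z'_\eps$ by replacing $\delta$, on the edges in $E'$, with
the normal density of variance $\eps$. Integrating over $W$ produces inverse
square roots of Gram determinants, with $\eps$ added to some diagonal entries.
So $Z_\eps\le Z$. By Fatou's lemma, $\liminf_{\eps\to0}Z'_\eps\ge Z'$. It remains
to show that $Z_\eps\ge Z'_\eps$.

Each normal density is a positive mixture of the functions
$e^{i\tau_{uv}X_u\cdot X_v}$. Fix the $\tau_{uv}$, and integrate out all vectors
except $x=X_a$ and $y=X_b$. The result has the form
\[
c_\tau\exp\big(-\beta_1|x|^2-\beta_2|y|^2+i\beta_3\,x\cdot y\big).
\]
The $\beta_j$ are real, because changing the signs of the vectors in $W$
conjugates the integrand. The constant $c_\tau$ is a positive multiple of
$\det(I+MM^{\sf T})^{-d/2}$, where $M$ is the matrix of the $\tau_{uv}$ with
$u\ne a$ and $v\ne b$. Against $\delta(x\cdot y)$, the oscillating factor equals
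$1$. Against $p_0/(|x||y|)$, its real part is at most $1$. Finally, these two
weights have the same integral against every function of $|x|$ and $|y|$. Hence
$Z_\eps\ge Z'_\eps$.
\end{proof}

\section{Open problems}

\begin{problem}
Determine the growth of $d_0(k)$. Is it linear in $k$?
\end{problem}

\begin{problem}
By the definition of the theta function \cite{L79}, the double cap
$\{(x\cdot e)^2>1/\vartheta(\overline G)\}$ contains no homomorphic image of $G$.
For which graphs $G$ is it the largest such set in high dimension? Odd cycles
are a natural first case.
\end{problem}

\begin{problem}
Does Sidorenko's inequality hold for every rotation invariant measure on pairs
of points of $S^{d-1}$?
\end{problem}

\end{document}
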